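\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\epsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{On the Image of the Monodromy Map for Polynomial Opers on the Riemann Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Stokes data of a polynomial oper of rank $n$ and degree $d$ form a polygon with $n+d$ vertices in $\C\mathbb{P}^{n-1}$. For $n=2$, Nevanlinna and Sibuya determined which polygons occur. We prove that for all $d\ge n\ge2$ the polygons which occur are dense among all polygons, although there are usually too few opers to fill an open set. We also prove that a generic polygon occurs exactly if and only if $1/n+1/d\ge1/2$. The proofs rest on an asymptotic formula for the Stokes data of opers whose spectral curves approach a real nodal curve.
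\end{abstract}

\section{Introduction}

This paper is about the inverse monodromy problem for the equation $L\psi=0$, where
\begin{equation}\label{oper}
L=\partial^n+p_1(z)\partial^{n-1}+\dots+p_n(z),\qquad \partial=\frac{d}{dz},
\end{equation}
and the $p_j$ are polynomials. Fix integers $d\ge n\ge2$, put $\rho=d/n$, and suppose that $\deg p_j\le j\rho$. Let $c_j$ be the coefficient of $z^{j\rho}$ in $p_j$, which is zero unless $j\rho\in\Z$. We call $L$ a \textit{polynomial oper of type $(n,d)$} if its \textit{leading polynomial} $\xi^n+c_1\xi^{n-1}+\dots+c_n$ has distinct roots. A scalar gauge transformation removes $p_1$, so these operators are meromorphic $\mathrm{SL}(n,\C)$-opers on the sphere with one pole. They include the cyclic opers $\partial^n-p(z)$ studied by C.~Alley \cite{alley}.

The monodromy of $L$ consists of its Stokes data at infinity. As we recall in Section 2, these data amount to a point of the space of polygons
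\begin{multline*}
\mathcal{B}=\{(\ell_1,\dots,\ell_{n+d})\in(\C\mathbb{P}^{n-1})^{n+d}\mid\\ \text{any $n$ cyclically consecutive $\ell_k$ are independent}\}.
\end{multline*}
For a cyclic oper the $\ell_k$ are the lines of subdominant solutions. In Section 3 we define a manifold $\mathcal{O}_{n,d}$ of marked opers and the monodromy map $\nu:\mathcal{O}_{n,d}\to\mathcal{B}$.

For $n=2$ the image of $\nu$ is the set of polygons with at least three distinct vertices. This is the theorem of R.~Nevanlinna \cite{nevanlinna} and Y.~Sibuya \cite{sibuya}. In higher rank no such statement can hold in general. Modulo projective transformations $\mathcal{B}$ has dimension $(n-1)(d-1)$, while for large $n$ the opers depend on only about half as many parameters. Our main result is that the theorem nevertheless survives up to approximation.

\begin{theorem}\label{dense}
For all $d\ge n\ge2$, the image of $\nu:\mathcal{O}_{n,d}\to\mathcal{B}$ is dense in the classical topology.
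\end{theorem}

We also determine when approximation can be replaced by equality for generic polygons.

\begin{theorem}\label{exact}
If $1/n+1/d\ge1/2$, the image of $\nu$ contains a nonempty Zariski open subset of $\mathcal{B}$. Otherwise it has measure zero.
\end{theorem}

Besides $n=2$, the first case consists of the types $(3,3)$, $(3,4)$, $(3,5)$, $(3,6)$ and $(4,4)$. For example, a generic octagon in $\C\mathbb{P}^2$ is the polygon of an equation $\psi'''+p\psi'+q\psi=0$ with $\deg p\le3$ and $\deg q=5$. We do not determine the omitted set in these five cases.

The proof goes as follows. In Section 3 we compute the kernel of $d\nu$ for all polynomial opers, which gives the second half of Theorem \ref{exact}. In Section 4 we construct spectral curves with rational components, only real nodes, and rationally independent periods. In Section 5 we attach to such a curve a Zariski open chart of $\mathcal{B}$, with a cross-ratio for each node and a holonomy for each real cycle. In Section 6 we compute, in this chart, the limiting Stokes data of opers with a large parameter $R$. The holonomies contain terms of sizes $R$ and $\log R$ in their exponents. In Section 7 we apply Kronecker's theorem once at each of these scales and reach a dense set of limits.

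The rank two theory is well developed. I.~Bakken \cite{bakken} proved that $\nu$ is an immersion. The image of the monodromy map was found by Gallo, Kapovich and Marden \cite{gkm} for closed surfaces, and by Gupta and Mj \cite{gupta} for poles of order greater than two. These proofs build a developing map by cutting and pasting, a method which is not available for $n\ge3$. In higher rank, immersion theorems are due to Alley \cite{alley} for cyclic opers with $n\mid d$, and to Sanders \cite{sanders} for closed surfaces. Asymptotics of the monodromy of cyclic opers were studied by Acosta \cite{acosta} and, numerically, by Dumas and Neitzke \cite{dumas}. We know of no earlier description of the closure of the image of $\nu$ for general $n$.

Several ideas used here come from elsewhere. That Stokes data should be asymptotic to exponentials of periods is the picture of Gaiotto, Moore and Neitzke \cite{gmn}. Our chart is of the kind associated to exact Lagrangians in \cite{stwz} and to real morsifications in \cite{fpst}, and the use of Chebyshev curves as morsifications goes back to Gusein-Zade \cite{gz}. Logarithmic terms at nodes are familiar from singular Bohr--Sommerfeld rules \cite{cdv}. Masoero \cite{masoero} used WKB analysis to find cubic oscillators with prescribed Stokes data. The exceptional types in Theorem \ref{exact} agree with the list of complete theories of Cecotti and Vafa \cite{cv}.

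\section{The Stokes Phenomenon}

We describe Stokes data by flags. See \cite{boalch} for the equivalence with Stokes matrices, and \cite{stwz,doucot} for the description by polygons. Throughout,
$$e=\gcd(n,d),\qquad n=en',\qquad d=ed'.$$

\begin{definition}
Let $h_1,\dots,h_n$ be continuous real functions on a manifold, defined locally and up to permutation. A point is \textit{ordinary} if their values there are distinct. A \textit{flag system} assigns a complete flag in $\C^n$ to each ordinary point, subject to the following condition. Near every point, ordinary or not, there is a basis $v_1,\dots,v_n$ such that the flag at $x$ is obtained by listing the $v_j$ in increasing order of $h_j(x)$.
\end{definition}

On a circle where all zeros of the $h_i-h_j$ are simple, a flag system is a cyclic sequence of flags in prescribed relative positions. Such systems therefore form a variety. We use a standard consequence of the Bruhat decomposition \cite{deligne}.

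\begin{itemize}
\item[$(*)$] Suppose that along an arc with ordinary endpoints each $h_i-h_j$ has at most one zero, which is simple. Then flag systems on the arc correspond bijectively and algebraically to pairs of flags at the endpoints, in the relative position given by the two orderings.
\end{itemize}

\begin{lemma}\label{transport}
Let the $h_j$ and their derivatives along $S^1$ be continuous on $S^1\times[0,1]$. Suppose that on each circle all zeros of the $h_i-h_j$ are simple. Then the varieties of flag systems on the two boundary circles are canonically isomorphic. The two restrictions of a flag system on the cylinder correspond under this isomorphism.
\end{lemma}

\begin{proof}
Fix $t_0$ and choose one ordinary point in each ordinary arc of $S^1\times\{t_0\}$. For $t$ near $t_0$, statement $(*)$ applies to the arcs of $S^1\times\{t\}$ between these points. So a flag system on that circle is equivalent to its flags at the chosen points, whose relative positions do not depend on $t$. Now use compactness of $[0,1]$.
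\end{proof}

We call this isomorphism \textit{transport}. It depends only on the homotopy class of the family of functions.

Let $\xi_1,\dots,\xi_n$ be the roots of the leading polynomial of $L$. The next statement is the classical existence theorem, applied in the variable $z^{1/n'}$.

\begin{theorem}[\cite{wasow,sibuya68}]\label{existence}
Given an oper and a direction at infinity, there is a sector about that direction with the following property. Every nearby oper $L$ has a basis of solutions $\psi_j$, holomorphic in $L$, such that
$$z^{-k\rho}\psi_j^{(k)}=z^{\theta_j}e^{Q_j(z)}\bigl(\xi_j^k+o(1)\bigr),\qquad 0\le k<n,$$
as $z\to\infty$ in the sector, uniformly in $L$. Here $Q_j$ is a polynomial in $z^{1/n'}$ with top term $\xi_jz^{\rho+1}/(\rho+1)$, and $\theta_j$ and $Q_j$ are holomorphic in $L$.
\end{theorem}

Put $h_j=\re(\xi_jz^{\rho+1})$ on the circle of directions. In each ordinary direction the solutions are filtered by their rate of growth. By Theorem \ref{existence}, these \textit{Stokes flags} form a flag system in the space of solutions.

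Suppose that the leading polynomial is $\xi^n-1$. Going around the circle, the subspaces of odd dimension and those of even dimension in the flag change alternately, each $n+d$ times. Let $\ell_1,\dots,\ell_{n+d}$ be the successive values of the line. Each subspace of dimension $k+1$ is the sum of two successive subspaces of dimension $k$, so it is spanned by $k+1$ consecutive lines. This identifies the variety of flag systems with $\mathcal{B}$, which is smooth and irreducible of dimension $(n-1)(n+d)$.

\section{The Monodromy Map and Isomonodromic Deformations}

The possible leading polynomials are the products $\prod_{c=1}^e(\xi^{n'}-a_c)$ with distinct roots, and they form a connected set. A \textit{marked oper} is an oper together with a basis of solutions and a homotopy class of paths from its leading polynomial to $\xi^n-1$. Marked opers form a complex manifold $\mathcal{O}_{n,d}$. Transporting the Stokes flags along the path defines the \textit{monodromy map}
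$$\nu:\mathcal{O}_{n,d}\to\mathcal{B}.$$
It is holomorphic, and its image is invariant under $\mathrm{GL}(n,\C)$.

Give $z$ weight $n$ and $\partial$ weight $d$, so that $L$ has weight $nd$. A tangent vector to $\mathcal{O}_{n,d}$ consists of a variation $\dot L$ and a variation $\dot\psi$ of each marked solution $\psi$. There is a unique operator $B$ of order less than $n$, with entire coefficients, such that $\dot\psi=B\psi$ for all of them. The operator $\dot L+LB$ kills every solution, so
\begin{equation}\label{jmu}
\dot L+[L,B]=CL
\end{equation}
for some operator $C$. In particular $B$ determines the tangent vector. Equation \eqref{jmu} is the scalar form of the deformation equation of Jimbo, Miwa and Ueno \cite{jmu} used in \cite{alley}.

\begin{proposition}\label{kernel}
The kernel of $d\nu$ is identified with the space of polynomial operators $B$ of order less than $n$ and weight at most $n+d$. This space is spanned by $\partial$, $z\partial$ and the $z^i$ with $i\le\rho+1$, together with $\partial^2$ if $d=n\ge3$.
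\end{proposition}

\begin{proof}
We first show that a tangent vector lies in the kernel if and only if $B$ has polynomial coefficients. Let $\psi_j$ be the basis of Theorem \ref{existence} near a direction $\alpha$. Then $\dot\psi_j-B\psi_j=\sum_iM_{ij}\psi_i$ for constants $M_{ij}$. The flag in a nearby ordinary direction is constant to first order exactly when $M_{ij}=0$ whenever $h_i>h_j$ there. Moreover $\dot\psi_j=O(|z|^K|e^{Q_j}|)$ for some $K$.

If $B$ is polynomial, the condition on $M$ follows by comparing growth. Conversely, suppose it holds on both sides of $\alpha$. Then $M_{ij}\ne0$ and $i\neq j$ imply $h_i(\alpha)<h_j(\alpha)$. Hence $B\psi_j=O(|z|^K|e^{Q_j}|)$ in a sector about $\alpha$, and the coefficients of $B$ grow polynomially there. As $\alpha$ is arbitrary, they are polynomials.

Now let $B$ be polynomial of weight $w>n+d$. Let $b(x,y)$ and $P(x,y)$ be the parts of highest weight of $B$ and $L$. The terms of weight $w+nd-n-d>nd$ in \eqref{jmu} show that $P$ divides the Poisson bracket $\{P,b\}$. The curve $P=0$ is reduced, so $b$ is locally constant on its smooth part. Being weighted homogeneous of positive weight, $b$ vanishes there. Thus $P$ divides $b$, which is impossible since $\deg_yb<n$.

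Finally, if $w\le n+d$ then $[L,B]$ has weight at most $nd$, and \eqref{jmu} defines a tangent vector for a suitable constant $C$.
\end{proof}

The operator \eqref{oper} has $\frac12((n+1)(d+1)+e-1)$ coefficients, and a basis adds $n^2$ parameters. So the image of $d\nu$ has everywhere the codimension
\begin{equation}\label{corank}
\tfrac12\bigl((n-3)(d-3)-e-1\bigr)+\lfloor\rho\rfloor+\chi,
\end{equation}
where $\chi=1$ if $d=n\ge3$ and $\chi=0$ otherwise. This number is zero for $n=2$. For $n=3$ it is zero exactly when $d\le6$. For $d=n\ge3$ it equals $(n-3)(n-4)/2$. For $d>n\ge4$ it is positive, because $e\le d-4$. Thus \eqref{corank} vanishes if and only if $1/n+1/d\ge1/2$.

\section{Real Nodal Spectral Curves}

Let $T_m$ denote the Chebyshev polynomials and write $T=T_{n'}$. Let $\mathcal{Q}$ be the vector space of tuples $q=(q_1,\dots,q_e)$ of polynomials of degree at most $d'$. Write $q_c=\lambda_cT_{d'}+\dots$. We map $e$ copies of $\C$ to the plane by
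$$u\longmapsto(x,y)=(T(u),q_c(u)).$$
Put $x=\cos\phi$. The $n$ sheets of this curve over the $x$-plane are
$$y_j(\phi)=q_c\Bigl(\cos\frac{\phi+2\pi l}{n'}\Bigr),\qquad j=(c,l),\quad l\in\Z/n'.$$
The curve has equation $P_q(x,y)=\prod_j(y-y_j)=0$.

Let $\mathcal{Q}^\circ$ be the Zariski open set where the $\lambda_c^{n'}$ are distinct and nonzero, the map is an immersion, and the only singularities of the image are nodes lying over distinct points $x\ne\pm1$. We call $q\in\mathcal{Q}^\circ$ \textit{admissible} if it is real and every $y_i-y_j$ has only real simple zeros.

Admissible tuples exist. Take $q_c=\lambda_cT_{d'}$ with distinct $\lambda_c>0$. Then each $y_i-y_j$ has the form $A\cos(\rho\phi+\theta)$ with $A\ne0$. Its zeros are real and simple, and remain so under small real perturbations. Since $d'\ge n'$, the values of $y$ at the distinct points of a fibre of $x$ are independent linear forms on $\mathcal{Q}$. So two coincidences in one fibre, a coincidence over $\pm1$, or a failure of immersion can occur only on a proper subvariety. A generic perturbation is therefore admissible.

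The discriminant of $P_q$ has degree $(n-1)d$. The projection to $x$ has $n-e$ simple ramification points, all over $\pm1$. Hence the number $\delta$ of nodes satisfies
\begin{equation}\label{delta}
2\delta+n-e=(n-1)d.
\end{equation}

Fix an admissible $q$. The part of the curve over $[-1,1]$ is a connected real graph $\Gamma$. Its \textit{vertices} are the nodes and the ramification points. It also has free ends over $\pm1$. Let $Z$ be the set of nodes. At each $z\in Z$ we call one branch the first and the other the second, and we let $u_z,u_z'$ be the corresponding preimages of $z$.

For a cycle $\gamma$ in $\Gamma$, let $m_z(\gamma)$ be the net number of times that $\gamma$ passes from the second branch to the first at $z$. For $\eps\in\C^Z$ define $\langle\eps\rangle\in H^1(\Gamma,\C)$ by
$$\langle\eps\rangle(\gamma)=\sum_zm_z(\gamma)\eps_z.$$
The graph $\Gamma$ is made from $e$ intervals by identifying pairs of points. So it is homotopy equivalent to a graph with one edge for each node, and $\eps\mapsto\langle\eps\rangle$ is surjective over $\Z$, $\R$ and $\C$.

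On the $c$-th copy of $\C$ put $S(u)=\int_0^uq_c\,dT$. The periods of $y\,dx$ form the class
$$\Pi(q)=\langle\Delta\rangle,\qquad\Delta_z=S(u_z')-S(u_z).$$
This class is real for admissible $q$ and extends holomorphically to nearby complex $q$.

\begin{lemma}\label{irrational}
There is an admissible $q$ such that $\Pi(q)(\gamma)\ne0$ for every nonzero $\gamma\in H_1(\Gamma,\Z)$.
\end{lemma}

\begin{proof}
By Baire's theorem it suffices to exclude an identity $\sum m_z\Delta_z=0$ on an open subset of $\mathcal{Q}^\circ$ in which some $m_z\ne0$. The pair $(u_z,u_z')$ lies on an irreducible component $X$ of the curve $T(u)=T(u')$. Off the diagonal, the condition $y(u)=y(u')$ is a nonzero linear condition on $q$. So the triples $(q,u,u')$ satisfying it, with $(u,u')\in X$, form an irreducible variety. By analytic continuation in $\mathcal{Q}^\circ$ we may therefore move $z$ to any node on $X$, for any $q\in\mathcal{Q}^\circ$.

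Suppose first that $u_z$ and $u'_z$ lie on different copies $c,c'$. On a branch of $X$ at infinity we have $u'\sim\omega u$ with $\omega^{n'}=1$, and
$$q_c(u)-q_{c'}(u')=au^{d'}+bu^{d'-1}+\dots.$$
Here $a$ is a multiple of $\lambda_c-\omega^{d'}\lambda_{c'}$. At a generic point of the hyperplane $a=0$ we have $b\ne0$, and the leading coefficients on the other branches at infinity are nonzero. As $q$ tends to this point, exactly one node escapes to infinity, with $u\sim-b/a$. We may take it to be $z$. Integrating against $dT$ shows that $\Delta_z$ is asymptotic to a nonzero multiple of $bu^{n'+d'-1}$. The other terms stay bounded, a contradiction.

Suppose now that $u_z$ and $u_z'$ lie on the same copy. Then $n'\ge2$, so $d'\ge3$. The component $X$ is parametrized by two sheets $(c,l)$ and $(c,l')$. It meets the diagonal at $\phi=-\pi(l+l')$, in a critical point $u_0$ of $T$. Choose a coordinate $v$ with $T=T(u_0)+v^2$. Then
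$$y(v)-y(-v)=2v(a+bv^2+\dots),$$
where $a$ is a nonzero multiple of $q_c'(u_0)$.

Consider a generic point of the hyperplane $a=0$. Since $d'\ge3$, we have $b\ne0$ there, and no form $y(u)-y(u')$ with $u\ne u'$ vanishes on the hyperplane. By Bertini's theorem, the curve has one cusp, at $u_0$, and its other singularities are nodes. For small $a\neq0$ the cusp becomes a node, which we may take to be $z$. It has $v^2\sim-a/b$, and $\Delta_z$ is asymptotic to a nonzero multiple of $bv^5$. A small loop around the hyperplane changes the sign of $\Delta_z$ and fixes the other terms. Hence $m_z=0$, again a contradiction.
\end{proof}

\begin{lemma}\label{submersion}
If $1/n+1/d\ge1/2$, then $d\Pi$ is surjective at every admissible $q$.
\end{lemma}

\begin{proof}
Suppose that $\gamma\in H_1(\Gamma,\C)$ annihilates the image of $d\Pi$. Consider the functional
$$F\longmapsto\sum_zm_z(\gamma)\bigl(F(u_z')-F(u_z)\bigr)$$
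on tuples of polynomials of degree at most $n'+d'$. The motion of the nodes does not contribute to $d\Pi$, since $y(u_z)=y(u_z')$. So the functional kills every primitive of a form $\dot q\,dT$, that is, every $F$ whose derivative vanishes at the critical points of $T$. It also kills $y$ and $xy$.

Under our hypothesis, either $n'=1$, or $e=1$ and $n'\le3$. In the latter case $T$ has at most two critical points, with distinct critical values, and $y'\ne0$ at them. So in both cases the listed tuples span, and the functional is zero. By \eqref{delta} and symmetry, each copy of $\C$ contains $en'd'-n'-d'+1$ preimages of nodes. By hypothesis this is at most $n'+d'+1$. Interpolation gives $m_z(\gamma)=0$ for all $z$, so $\gamma=0$.
\end{proof}

From now on, $h_1,\dots,h_n$ denote the values of $-\im S$ on the sheets of an admissible curve. They vanish on $[-1,1]$. Off this segment no $h_i-h_j$ has a critical point, because $y_i\ne y_j$. Write $\phi=\alpha+i\beta$. The curves $\beta=\mathrm{const}>0$ are ellipses filling $\C\setminus[-1,1]$.

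\begin{lemma}\label{sweep}
Let $g=h_i-h_j$ with $i\ne j$. At any point where $\beta>0$ and $g_\alpha=0$, we have $gg_\beta>0$ and $gg_{\alpha\alpha}<0$. In particular, all zeros of $g$ on each ellipse are simple.
\end{lemma}

\begin{proof}
We have $g=-\im f(\phi)$, where $f$ is real and periodic and $f'=-(y_i-y_j)\sin\phi$. This is a trigonometric polynomial with only real zeros. So $f''/f'$ is a positive multiple of a sum of cotangents, and $\im(f''/f')<0$ for $\beta>0$. Where $g_\alpha=0$, the value $f'$ is real and nonzero, and
$$g_\beta=-f',\qquad g_{\alpha\alpha}=g_\beta\,\im(f''/f').$$
Thus $g_\beta g_{\alpha\alpha}<0$. The zeros of $g_\alpha$ therefore form curves parametrized by $\beta\in(0,\infty)$. Along each of them $g$ has derivative $g_\beta\ne0$ and tends to $0$ as $\beta\to0$. So $g$ has the sign of $g_\beta$.
\end{proof}

As $\beta\to\infty$, the functions $e^{-(\rho+1)\beta}h_j$ converge, up to a positive constant, to those of Section 2 for the roots $\xi_j=\lim iy_j/x^\rho$. Fix a path from this leading polynomial to $\xi^n-1$. Lemmas \ref{transport} and \ref{sweep} then identify the variety of flag systems on any ellipse with $\mathcal{B}$.

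\section{Configurations of Lines}

Two sheets meet at each vertex of $\Gamma$. Put $m=1$ at a ramification point and $m=2$ at a node. The locus where these two sheets have equal $h$ divides a small disc into $m+2$ sectors $\Omega_0,\dots,\Omega_{m+1}$, numbered counterclockwise. In each sector one of the two sheets is \textit{lower}, meaning that it has the smaller $h$. At a node we number so that the first branch is lower in $\Omega_0$ and $\Omega_2$.

Near the real axis $h_j\approx-y_j\im x$. So each edge at the vertex is the lower sheet in one of the two sectors bordering it. In this way the four sectors at a node correspond to its four edges. At a ramification point, two sectors correspond to its edges and the third is unmatched.

\begin{definition}
A \textit{configuration} assigns a line in $\C^n$ to each edge of $\Gamma$ and to each unmatched sector. We require that the $n$ lines over a general point of $(-1,1)$ be independent, and that the $m+2$ lines at each vertex be distinct and span a plane.
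\end{definition}

We can build a configuration from left to right. We choose $n$ independent lines, then two more lines at each node and one at each ramification point. So configurations form a smooth irreducible variety $\mathcal{N}$. By \eqref{delta},
$$\dim\mathcal{N}=n(n-1)+2\delta+n-e=\dim\mathcal{B}.$$

A configuration defines a flag system on a thin ellipse. Along the edges, we use their lines as the local basis. For two sheets meeting at a vertex, we use the lines of $\Omega_k$ and $\Omega_{k+1}$ on the union of these sectors and their common boundary, attaching each line to the lower sheet of its sector. The two choices available in $\Omega_k$ have the same lower line and span the same plane, so they give the same flags. This defines an equivariant morphism $\Phi:\mathcal{N}\to\mathcal{B}$.

\begin{proposition}\label{chart}
The map $\Phi$ is an isomorphism onto a Zariski open subset of $\mathcal{B}$.
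\end{proposition}

\begin{proof}
The flags just above and just below a general point of $(-1,1)$ list the edge lines in opposite orders, so they determine these lines. The line of an unmatched sector is found by intersecting a flag in that sector with the plane of the vertex. Thus $\Phi$ is injective. An injective morphism between smooth irreducible complex varieties of equal dimension is an open embedding.
\end{proof}

To obtain coordinates we use the Airy and Weber equations
$$W''=\sigma W\quad(m=1),\qquad W''=(\sigma^2-2\eps-1)W\quad(m=2).$$
For $0\le k\le m+1$, let $W_k$ be the solution with
\begin{equation}\label{model}
W_k\sim\sigma^{\eps_k}e^{-s_k},\qquad s_k=\pm\tfrac{2}{m+2}\sigma^{(m+2)/2},
\end{equation}
near $\arg\sigma=2\pi k/(m+2)$, where the sign makes $s_k$ positive on that ray. For $m=1$ we have $\eps_k=-1/4$. For $m=2$ we have $\eps_k=\eps$ for even $k$ and $\eps_k=-1-\eps$ for odd $k$.

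Consecutive $W_k$ are independent, and their Wronskians can be read off from \eqref{model}. For $m=2$ this gives
$$\frac{[W_0,W_1][W_2,W_3]}{[W_1,W_2][W_3,W_0]}=e^{2\pi i\eps}.$$
So the four lines are distinct if and only if $\eps\notin\Z$.

Given a configuration, choose $\eps\in(\C\setminus\Z)^Z$ such that the cross-ratio at each node $z$ is $e^{2\pi i\eps_z}$. At each vertex there are generators of its lines which satisfy the same linear relations as the $W_k$, and they are unique up to a common scalar. An oriented edge joining two vertices thus receives two generators. The ratio of the initial one to the final one is a cochain, whose class $t\in H^1(\Gamma,\C^*)$ is well defined. Building from left to right, we see that every pair $(\eps,t)$ occurs and determines the configuration up to $\mathrm{GL}(n,\C)$. We call $(\eps,t)$ its \textit{coordinates}. They are local holomorphic coordinates on $\mathcal{N}/\mathrm{GL}(n,\C)$.

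\section{Monodromy of Opers Near a Nodal Curve}

Fix an admissible $q^0$, and let $q$ be a nearby complex tuple. Given $\eta\in\C^Z$, consider the $1$-form on the normalized curve
$$\sum_z\eta_z\Bigl(\frac{du}{u-u_z}-\frac{du}{u-u_z'}\Bigr),$$
where each fraction is placed on the copy of $\C$ containing its pole. Write it as $\omega_j\,dx$ on the $j$-th sheet, and put
$$P^1(x,y)=\sum_j\omega_j\prod_{i\ne j}(y-y_i).$$
This expression is single valued in $x$. It is bounded near the vertices, because the singular parts on the two sheets are opposite. Since $\omega_j=O(1/x)$ at infinity, $P^1$ is a polynomial of weight less than $nd$.

Let $R$ be large and $\hbar=1/R$. In $P_q+\hbar P^1$, replace $x^ky^l$ by $x^k(-i\hbar\partial_x)^l$ and make the result monic. This is an oper of type $(n,d)$ in the variable $x$. If $(a(x)+o(1))\exp(iR\int y\,dx)$ is a solution, then $a$ satisfies
\begin{equation}\label{amplitude}
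\frac{da}{a}=-\frac{P_{yy}}{2P_y}\,dy-i\omega\,dx,\qquad P=P_q.
\end{equation}
If the branches at $z$ have slopes $b$ and $b'$, the residues of \eqref{amplitude} at $u_z$ and $u_z'$ are $-b/(b-b')-i\eta_z$ and $b'/(b-b')+i\eta_z$. So, given $\eps\in\C^Z$, we can choose $\eta$ to make them $\eps_z$ and $-1-\eps_z$. We denote the resulting oper by $L(R,q,\eps)$. We mark it with the path fixed in Section 4, extended by a positive rescaling and a short segment.

\begin{proposition}\label{main}
There is a continuous map $c:(\C\setminus\Z)^Z\to H^1(\Gamma,\C^*)$ with the following property. Suppose that, along a sequence $R\to\infty$,
$$q_R=q^0+O(R^{-1}\log R),\qquad\eps_R\to\eps\in(\C\setminus\Z)^Z,$$
and
$$\exp\bigl(iR\,\Pi(q_R)+\langle\eps_R+\tfrac12\rangle\log R\bigr)\to t\in H^1(\Gamma,\C^*).$$
Then, for suitable bases of solutions, $\nu(L(R,q_R,\eps_R))$ converges to the image under $\Phi$ of a configuration with coordinates $(\eps,c(\eps)t)$.
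\end{proposition}

The proof occupies the rest of this section. Limits are taken along the sequence, and the $h_j$ are those of $q^0$. The vector $Y=(\psi,\hbar\psi',\dots,\hbar^{n-1}\psi^{(n-1)})$ satisfies
$$\hbar Y'=(A^0+\hbar A^1)Y,$$
where $A^0$ is a companion matrix with eigenvalues $iy_j$. We begin with Sibuya's splitting theorem \cite[\S26]{wasow}, and include the argument because we need uniformity in the parameters.

\begin{lemma}\label{split}
Near any point $x_0$, a holomorphic gauge transformation $G^0+\hbar G^1+O(\hbar^2)$ brings the system to a block diagonal form $B^0+\hbar B^1+O(\hbar^2)$, with one block for each distinct root of $P_{q^0}(x_0,y)$. The neighborhood and the estimates are uniform for $q$ near $q^0$ and bounded $\eps$. The matrices $G^0,G^1,B^0,B^1$ are holomorphic in $(x,q,\eps)$, and $G^0$ is invertible.
\end{lemma}

\begin{proof}
Choose $G^0$ to split $A^0$, so that the matrix becomes $B^0+\hbar E$. A further transformation $1+\hbar N$, with $N$ off-diagonal, splits the system if
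$$\hbar N'=[B^0,N]+E_{\rm off}+\hbar(EN)_{\rm off}-\hbar N(E+\hbar EN)_{\rm diag}.$$
Let $\Lambda$ be the operator $[B^0,\cdot\,]$ at $(x_0,q^0)$ on off-diagonal matrices. It is invertible. Work on a convex polygon about $x_0$ on which, for each eigenvalue $\lambda$ of $\Lambda$, the function $\re\lambda x$ is maximal at a single corner. On the generalized $\lambda$-eigenspace, integrate along segments from that corner. This gives a right inverse of $\hbar\partial-\Lambda$ whose supremum norm is bounded independently of $\hbar$ and of the scale of the polygon. On a small polygon, the contraction principle then gives a bounded solution $N$. Its expansion on a smaller set follows from the equation and Cauchy's estimates.
\end{proof}

A block of size one gives a solution $(a+o(1))\exp(iR\int y\,dx)$, where $y$ is a sheet of the curve of $q_R$ and $a$ is a nonvanishing solution of \eqref{amplitude}. Blocks of size two occur only at vertices.

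\begin{lemma}\label{turning}
At a vertex $z$, the block of size two contains solutions $\psi_0,\dots,\psi_{m+1}$ whose linear relations converge to those of the $W_k$. Moreover
\begin{equation}\label{wkb}
\psi_k=R^{2\eps_{k}/(m+2)}\bigl(a_k(x)+o(1)\bigr)\exp\Bigl(iR\int_z^xy\,dx\Bigr),
\end{equation}
where $y$ is the lower sheet of $\Omega_k$ and the exponent $\eps_k$ is computed from $\eps_R$. This holds locally uniformly, in a fixed small disc, on $\Omega_k$ and on more than half of each adjacent sector. The function $a_k$ does not vanish and depends continuously on $\eps$.
\end{lemma}

\begin{proof}
As $A^0$ is a companion matrix, $\psi$ and $\hbar\psi'$ are coordinates on the block. So its solutions satisfy a second order equation. We remove the first order term and make the Liouville change of variable $\zeta$, with $\zeta=0$ at the vertex. The equation becomes
$$w_{\zeta\zeta}=\bigl(R^2\zeta^m+Rg(\zeta)\bigr)w,\qquad g=g^0+O(\hbar),$$
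where $g^0$ is holomorphic in $\zeta$ and the parameters. For $m=2$, comparison with the residues of \eqref{amplitude} gives $g^0(0)=-2\eps_z-1$.

Put $\sigma=R^{2/(m+2)}\zeta$. The equation is then $w_{\sigma\sigma}=fw$, where $f-\sigma^m$ is bounded on a disc of radius comparable to $R^{2/(m+2)}$. On compact sets it converges to the Airy or Weber equation.

Consider the region $|\arg s_k|\le5\pi/4$, $M\le|s_k|\le R/M$, with $M$ a large constant. Each of its points $s$ can be joined, by at most two segments in the $s_k$-plane, to a fixed positive point of size comparable to $R$. We can do this so that the segments stay at distance comparable to $|s|$ from the origin and $\re s_k$ increases at a definite rate. Along such paths $\re\int\sqrt f\,d\sigma$ is monotone, and
$$\int|f^{-1/4}(f^{-1/4})''\,d\sigma|=O(1/|s|).$$
The Liouville--Green theorem \cite[Ch.~6, Thm.~11.1]{olver} therefore gives a solution equal to $f^{-1/4}\exp(-\int\sqrt f\,d\sigma)(1+O(1/|s_k|))$ on the region. Expanding $\sqrt f$ and multiplying by a constant, we obtain
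$$w_k=\sigma^{\eps_k}e^{-s_k}A_k(\zeta)\bigl(1+O(|\sigma|^{-1/2})+o(1)\bigr).$$
Here $A_k$ is the exponential of the integral from $0$ to $\zeta$ of $\mp g/(2\sqrt\zeta)$ for $m=1$, and of $\mp(g-g(0))/(2\zeta)$ for $m=2$.

For fixed $\sigma$ we have $A_k\to1$. So the $w_k$ are locally bounded in $\sigma$, and every limit solves the model equation and satisfies \eqref{model}. Hence $w_k\to W_k$, and the linear relations converge. For fixed $\zeta\ne0$, the same formula gives \eqref{wkb}.
\end{proof}

For a solution $\psi$, write $\|\psi\|_x=|Y(x)|$. We call a sequence of bases $\psi_1,\dots,\psi_n$ \textit{adapted} on an open set if
$$\Bigl\|\sum c_j\psi_j\Bigr\|_x=e^{o(R)}\max_j|c_j|e^{Rh_j(x)},$$
uniformly in $c$ and locally uniformly in $x$. We have $|e^{iRS}|=e^{Rh+O(\log R)}$ on the curve of $q_R$. So Lemma \ref{split} gives adapted bases near every point not under a vertex. The bases formed using two consecutive solutions from Lemma \ref{turning} are also adapted. Adaptedness is unaffected by multiplying the vectors by factors $R^{O(1)}$.

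If $\varphi$ is adapted, then $\psi_j=\sum_i\varphi_iC_{ij}$ is adapted if and only if both $C$ and $C^{-1}$ satisfy
\begin{equation}\label{bound}
|C_{ij}|\le e^{R(h_j-h_i)(x)+o(R)}
\end{equation}
locally uniformly.

Once the spaces of solutions are identified with $\C^n$, we call a point \textit{good} if near it there is an adapted sequence of bases converging to a basis of $\C^n$. By \eqref{bound}, the limiting bases define a flag system on the open set of good points.

\begin{lemma}\label{core}
For suitable identifications, all points near $[-1,1]$ and not under a vertex are good. Their flag system is that of a configuration with coordinates $(\eps,c(\eps)t)$.
\end{lemma}

\begin{proof}
Cover $[-1,1]$ by a chain of discs to which Lemmas \ref{split} and \ref{turning} apply, each containing at most one point under a vertex. Near a real point common to two consecutive discs, we have two adapted bases indexed by the edges. Each $h_j-h_i$ takes negative values there. So by \eqref{bound} the transition matrix is diagonal up to exponentially small entries. Its diagonal entries are asymptotic to the ratios of the leading terms of the solutions.

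Consider an edge from a vertex $z$ to a vertex $z'$. By \eqref{wkb}, the ratio of the solutions assigned to it at its two ends is
$$(c_E(\eps)+o(1))\,R^{\kappa-\kappa'}\exp\Bigl(iR\int_z^{z'}y\,dx\Bigr).$$
Here $c_E$ is continuous and nonzero, and $\kappa,\kappa'$ are the exponents of $R$ in \eqref{wkb} at the two ends. These ratios and their inverses are $R^{O(1)}$.

Multiply the ratios around a cycle. The exponents cancel at ramification points, and also at nodes where the cycle stays on one branch. A passage from the second branch to the first contributes $\eps_z/2+(1+\eps_z)/2$. So the class of the ratios in $H^1(\Gamma,\C^*)$ converges to $c(\eps)t$, where $c$ is the class of the $c_E$.

Rescale the solutions at each vertex by a common factor $R^{O(1)}$, so that the ratios equal $1$ on a spanning tree. Then all the ratios converge in $\C^*$. Normalize the solutions in blocks of size one by continuing along their edges. After these rescalings the off-diagonal entries are still exponentially small. So all transition matrices converge to invertible diagonal matrices, and the relations at the vertices converge to those of the $W_k$. Use the basis in one disc to identify the solutions with $\C^n$. Then all our solutions converge, and their limits span a configuration with the stated coordinates.
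\end{proof}

The next lemma carries this information away from the segment.

\begin{lemma}\label{propagate}
Every point of $\C\setminus[-1,1]$ is good.
\end{lemma}

\begin{proof}
The good set is open and contains all thin ellipses. So it suffices to show that a point $\phi_0=\alpha_0+i\beta_0$ is good if all points with $0<\beta<\beta_0$ are. Let $\varphi$ be an adapted basis near $\phi_0$. For small $s>0$, put $\phi_\pm=\phi_0\pm s-is^2$. Lemma \ref{sweep} and Taylor's formula give the following for $g=h_j-h_i$.
\begin{itemize}
\item[(a)] If $g(\phi_0)=0$, then $g$ has exactly one zero between $\phi_-$ and $\phi_+$ on their ellipse, and it changes sign there.
\item[(b)] If $g(\phi_0)>0$, then $g>0$ on this arc, and $\min_\pm g(\phi_\pm)<g(\phi_0)$.
\end{itemize}

Let $\psi^\pm=\varphi C^\pm$ be convergent adapted bases near $\phi_\pm$. Let $D$ be the diagonal matrix with entries $e^{Rh_j(\phi_+)}$. Since the $h_j-h_i$ have no critical points, \eqref{bound} at nearby points shows that $DC^+D^{-1}$ and its inverse have exponentially small off-diagonal entries. Their diagonal entries are therefore $e^{o(R)}$, and so are the reciprocals of these entries. By Gaussian elimination we can multiply $\psi^+$ by a matrix tending to the identity so that $C^+$ becomes triangular for the ordering at $\phi_+$. The bounds \eqref{bound} at $\phi_+$ are preserved. We do the same at $\phi_-$.

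The flags of $\psi^\pm$ are now the two flags obtained by listing $\varphi$ in the orders at $\phi_\pm$. Their limits have the same relative position, by (a), (b) and $(*)$, because the arc between $\phi_-$ and $\phi_+$ is good. Pairs of flags in a given relative position form a single orbit of $\mathrm{GL}(n,\C)$, and the orbit map has local sections. So there are bases $\psi=\varphi C$, converging to a basis, which give both flags when listed in the two orders.

The matrix $C$ is triangular for both orderings. By (a), an off-diagonal entry $C_{ij}$ vanishes unless $h_j(\phi_0)>h_i(\phi_0)$. Furthermore $C$ is the product of $C^\pm$ with a triangular matrix which is bounded together with its inverse. Hence $C$ and $C^{-1}$ satisfy \eqref{bound} at both $\phi_+$ and $\phi_-$. By (b), they satisfy it on a neighborhood of $\phi_0$. Thus $\psi$ is adapted there.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
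By Lemmas \ref{transport}, \ref{core} and \ref{propagate}, it remains to show that in each ordinary direction the Stokes flag converges to the limiting flag at a distant point of the ray.

On the ray, use the variable $\tau=R|x|^{\rho+1}/(\rho+1)$ and the vector with entries $(\hbar x^{-\rho})^k\psi^{(k)}$. The system then has a constant diagonalizable matrix, plus an error which is uniformly small for large $|x|$ and $R$. The eigenvalues have real parts $\mu_1<\dots<\mu_n$. Far out on the ray, $h_1<\dots<h_n$, and $R\,dh_j/d\tau$ is close to $\mu_j$.

In eigencoordinates, consider the cone where the last $n-k$ components have norm at least that of the first $k$. It is forward invariant, and solutions inside it grow at a rate at least $\mu_{k+1}-\theta$, where $\theta$ is as small as we wish. A solution in the $k$-th subspace of the Stokes flag thus never enters the cone. Hence it grows at a rate at most $\mu_k+\theta$ on every interval, up to a fixed factor.

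Expand such a solution as $\sum c_j\psi_j$ in a convergent adapted basis near a distant point $x_1$, with $\max|c_j|=1$. Compare its norms at $x_1$ and at a slightly farther point. For large $R$, the growth bound forces the maximum of $|c_j|e^{Rh_j(x_1)}$ to be attained at an index $j\le k$. Therefore $|c_j|\le e^{R(h_k-h_j)(x_1)}\to0$ for $j>k$, as required.
\end{proof}

\section{Proof of Theorems \ref{dense} and \ref{exact}}

\begin{proof}[Proof of Theorem \ref{dense}]
Choose $q^0$ as in Lemma \ref{irrational} and put $\Pi=\Pi(q^0)$. By Kronecker's theorem, the line $\R\Pi$ is dense in the torus $H^1(\Gamma,\R)/H^1(\Gamma,\Z)$. Let $\mathcal{E}$ be the set of $\eps\in(\C\setminus\Z)^Z$ such that
$$\re\langle\eps+\tfrac12\rangle=\kappa\Pi\qquad\text{for some }\kappa\in\R.$$
The map $\langle\cdot\rangle$ is surjective over $\Z$ and over $\R$, so $\mathcal{E}+\Z^Z$ is dense in $\C^Z$. Cross-ratios depend only on $\eps$ modulo $\Z^Z$. Hence the configurations having coordinates $(\eps,t)$ with $\eps\in\mathcal{E}$ are dense in $\mathcal{N}$. By Proposition \ref{chart}, it suffices to approximate their images under $\Phi$.

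Fix $\eps\in\mathcal{E}$ and the corresponding $\kappa$. For $v\in\R^Z$ put
$$q_R=\Bigl(1+i\kappa\frac{\log R}{R}\Bigr)q^0,\qquad\eps_R=\eps+\frac{v}{\log R}.$$
Scaling $q$ scales $\Pi$ by the same factor. So the real terms of size $\log R$ cancel, and
$$iR\,\Pi(q_R)+\langle\eps_R+\tfrac12\rangle\log R=\langle v\rangle+i\bigl(R\,\Pi+\langle\im\eps\rangle\log R\bigr).$$
The real part $\langle v\rangle$ is arbitrary.

The imaginary part accumulates at every point of the torus $H^1(\Gamma,\R)/2\pi H^1(\Gamma,\Z)$ as $R\to\infty$. Indeed, given $\theta>0$, every segment of $\R\Pi$ of some fixed length is $\theta$-dense in the torus, and the variation of $\log R$ on such a segment tends to zero. So for every $t\in H^1(\Gamma,\C^*)$ there are $v$ and a sequence $R\to\infty$ satisfying the hypothesis of Proposition \ref{main}. Since $c(\eps)t$ is then arbitrary, the theorem follows.
\end{proof}

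The opers used in this proof all have the same leading polynomial after a rescaling of the variable. In particular, when $n$ and $d$ are coprime, the opers with leading polynomial $\xi^n-1$ already have dense image.

\begin{proof}[Proof of Theorem \ref{exact}]
If $1/n+1/d<1/2$, the number \eqref{corank} is positive, and the image has measure zero by Sard's theorem.

Suppose that $1/n+1/d\ge1/2$, and fix an admissible $q^0$. We show that the image contains $\Phi(\mathcal{N})$. Take a configuration and write its coordinates as $(\eps^0,c(\eps^0)e^{\tau^0})$, with $\tau^0\in H^1(\Gamma,\C)$. Choose $k_R\in H^1(\Gamma,\Z)$ at bounded distance from $R\,\Pi(q^0)/2\pi$.

By Lemma \ref{submersion}, $\Pi$ has a holomorphic local section through $q^0$. For $(\eps,\tau)$ in a small closed ball about $(\eps^0,\tau^0)$, use this section to define $q_R(\eps,\tau)$ by
$$iR\,\Pi(q_R)=\tau-\langle\eps+\tfrac12\rangle\log R+2\pi ik_R.$$
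Then $q_R=q^0+O(R^{-1}\log R)$ uniformly on the ball.

Apply Proposition \ref{main} to arbitrary convergent sequences in the ball. It shows that, for large $R$, the polygons of the opers $L(R,q_R(\eps,\tau),\eps)$ lie in the open set $\Phi(\mathcal{N})$, and that their coordinates converge uniformly to $(\eps,c(\eps)e^\tau)$. These coordinates are continuous in $(\eps,\tau)$. The limit map is a homeomorphism of the ball onto a neighborhood of the given coordinates. By invariance of degree, the given coordinates are attained for every large $R$. The image of $\nu$ is invariant under $\mathrm{GL}(n,\C)$, so it contains $\Phi(\mathcal{N})$, which is Zariski open by Proposition \ref{chart}.
\end{proof}

\end{document}
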